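\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\gl}{\operatorname{gl.dim}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\Db}{\mathcal{D}^b}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\def\k{\mathbb{K}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
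\numberwithin{equation}{section}

\begin{document}

\title[Algebras of global dimension two on threefolds]
{A realization of algebras of global dimension two on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the derived category of every finite-dimensional algebra of global dimension at most two is an admissible subcategory on a blow-up of any given smooth projective threefold. The dimension three is optimal. As an application, every birational class of threefolds contains a variety with a phantom.
\end{abstract}

\keywords{Geometric realization, admissible subcategories, blow-ups, phantoms}
\maketitle

\section*{Introduction}

Exceptional collections relate coherent sheaves to representations of finite-dimensional algebras \cite{Bd}. In the opposite direction, Orlov \cite{O2,O3} proved that the derived category of any algebra of finite global dimension over an algebraically closed field is an admissible subcategory on some smooth projective variety. His varieties are towers of projective bundles, and their dimension grows with the algebra. This leaves the problem of how small the dimension can be. Belmans--Raedschelders \cite{BR} showed that surfaces are not enough, even for hereditary algebras. In dimension three, Kuznetsov \cite{Ku} realized one particular algebra of global dimension two, that of the Bondal quiver, on a blow-up of $\PP^3$ in two rational curves.

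A phantom is a non-zero admissible subcategory whose Grothendieck group and Hochschild homology vanish. The first ones were found in \cite{GO,BGKS}. Later, Krah \cite{Kr} constructed a phantom on a rational surface, and Kalck \cite{Ka} transferred it to a finite-dimensional algebra. Recently, Liu--Shen \cite{LS} found phantoms for directed dg quivers with three vertices. Any complex variety of dimension at least four has a blow-up containing Krah's surface in codimension at least two. By the blow-up formula \cite{O1}, it therefore has a birational model with a phantom. This argument gives nothing for threefolds, where the centers are points and curves.

Here we solve the realization problem for the class of all algebras of global dimension at most two. This class contains the path algebras of acyclic quivers, the canonical algebras, the Auslander algebras and all directed algebras with three vertices. We first embed such an algebra into one with a very restricted quiver and relations, called a layered algebra (see Definition~\ref{def:layered}). We then realize every layered algebra by a configuration of rational curves lying over one point of a threefold (see Construction~\ref{cons:X}). The coefficients of the relations are encoded by the positions of points on these curves.

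\begin{theorem}[Theorem~\ref{thm:main} and Corollary~\ref{cor:sharp}]
Let $A$ be a finite-dimensional algebra with $\gl A\leq 2$, let $Y$ be a smooth projective threefold and let $p\in Y$ be a closed point. There is a composition $\pi\colon X\to Y$ of blow-ups at points and smooth rational curves over $p$, and a fully faithful exact functor
\[
\Db(A)\hookrightarrow\Db(X)
\]
with admissible image. In particular, $\Db(A)$ embeds in the derived category of a rational threefold. There are such $A$ which embed on no variety of dimension less than three.
\end{theorem}

Since $Y$ is arbitrary, this supplies the missing dimension in the statement about birational models above.

\begin{theorem}[Theorem~\ref{thm:phantom}]
Every smooth projective threefold has a blow-up, at points and smooth rational curves over a single point, whose derived category contains a phantom.
\end{theorem}

This applies, for instance, to abelian and Calabi--Yau threefolds. We do not treat global dimension greater than two. Our threefolds are not Fano, so the question whether a Fano threefold can carry a phantom \cite[Problem~21]{JS} remains open.

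Section~\ref{sec:alg} contains the reduction to layered algebras (Proposition~\ref{prop:reduction}). It adapts the idea of Neeman--Ranicki--Schofield \cite{NRS} of recovering an algebra from a directed one by inverting arrows. In Section~\ref{sec:curves}, we build the threefold $X$. As in \cite{Ku}, intersection points of successively blown-up curves will give arrows. In Section~\ref{sec:real}, we compute an exceptional collection on $X$ (Proposition~\ref{prop:End}) and deduce both theorems.

\subsection*{Conventions}
The ground field $\k$ is algebraically closed, of any characteristic. Modules are finite-dimensional left modules, viewed as representations, and $\Db(A)=\Db(\md A)$. An arrow or path $\alpha$ goes from $\alpha^-$ to $\alpha^+$, and $yx$ means $x$ followed by $y$. Varieties are smooth, projective and connected. Pull-backs and restrictions of complexes are derived. A divisor and its total transforms, or an object and its pull-backs, are denoted by the same letter. We write $\Hom^\bullet(F,G)=\bigoplus_i\Hom(F,G[i])$, and call $F$ \emph{acyclic} if $\RG(F)=0$.

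\section{Quivers with relations and layered algebras}\label{sec:alg}

\subsection{Relations and Euler forms}

Let $B=\k Q/\fa$, where $Q$ is a finite quiver with arrow ideal $\fr$, and $\fa$ is an admissible ideal. A \emph{minimal set of relations} is a set $R\subset\fa$ of linear combinations of parallel paths whose classes form a basis of $\fa/(\fa\fr+\fr\fa)$. The Euler form of $B$ is denoted by $\chi_B$.

\begin{lemma}\label{lem:euler}
Let $R$ be a minimal set of relations.
\begin{enumerate}
\item The $B$-modules are the nilpotent representations of $Q$ annihilated by $R$.
\item If $\gl B\leq 2$, then
\[
\chi_B(V,V')=\sum_{v\in Q_0}\langle v,v\rangle-\sum_{\alpha\in Q_1}\langle\alpha^-,\alpha^+\rangle+\sum_{\rho\in R}\langle\rho^-,\rho^+\rangle,
\]
where $\langle v,w\rangle=\dim V_v\cdot\dim V'_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Iterating $\fa=(R)+\fa\fr+\fr\fa$ gives $\fa\subseteq(R)+\fr^n$ for every $n$, which proves (1). For simple modules, $\dim\Ext^1(S_v,S_w)$ counts the arrows from $v$ to $w$, and $\dim\Ext^2(S_v,S_w)$ counts the elements of $R$ from $v$ to $w$, see \cite{Bo}. So (2) follows by bilinearity.
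\end{proof}

\begin{lemma}\label{lem:ff}
Let $A$ and $\Lambda$ be finite-dimensional algebras of global dimension at most two. Let $F\colon\md A\to\md\Lambda$ be an exact fully faithful functor whose essential image is closed under extensions. If $F$ preserves the Euler form, then $F\colon\Db(A)\to\Db(\Lambda)$ is fully faithful.
\end{lemma}

\begin{proof}
By assumption, $F$ is bijective on $\Hom$ and $\Ext^1$ between modules. Take an exact sequence $0\to\Omega\to P\to M\to0$ with $P$ projective. The map induced by $F$ on $\Ext^2$ is the composition
\[
\Ext^2_A(M,N)\cong\Ext^1_A(\Omega,N)\cong\Ext^1_\Lambda(F\Omega,FN)\to\Ext^2_\Lambda(FM,FN).
\]
It is injective, since $\Ext^1_\Lambda(FP,FN)\cong\Ext^1_A(P,N)=0$. The higher extension groups vanish on both sides, so equality of the Euler forms makes it bijective. The claim for complexes follows by induction on their length.
\end{proof}

\subsection{Layered algebras}

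\begin{definition}\label{def:layered}
A \emph{layered algebra} $\Lambda$ is given by the following data.
\begin{itemize}
\item The vertex set is a disjoint union of finite sets $I\sqcup J\sqcup K$.
\item Each $a\in I$ has a subset $J_a\subseteq J$, and there is one arrow $x_{m,a}\colon a\to m$ for each $m\in J_a$.
\item Each $s\in K$ has a subset $J_s\subseteq J$, and there is one arrow $y_{s,m}\colon m\to s$ for each $m\in J_s$. We put $J_{a,s}=J_a\cap J_s$.
\item Each $s\in K$ has a subset $I_s\subseteq I$ such that the sets $J_{a,s}$, $a\in I_s$, are non-empty and pairwise distinct. For each $a\in I_s$ there is one relation
\begin{equation}\label{eq:rel}
\sum_{m\in J_{a,s}}c^s_{a,m}\,y_{s,m}x_{m,a}=0,\qquad\text{with all }c^s_{a,m}\in\k^\times .
\end{equation}
\end{itemize}
There are no other arrows or relations.
\end{definition}

There are no paths of length three. Hence $\gl\Lambda\leq2$, and the relations \eqref{eq:rel} form a minimal set. The space of paths from $a$ to $s$ in $\Lambda$ has dimension
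\[
e(a,s)=\begin{cases}|J_{a,s}|-1&\text{if }a\in I_s,\\ |J_{a,s}|&\text{otherwise.}\end{cases}
\]

\begin{example}\label{exm:can}
Take $I=I_s=\{a\}$, $K=\{s\}$ and $J=J_a=J_s=\{1,2,3\}$. Then $\Lambda$ is the canonical algebra of type $(2,2,2)$, and $e(a,s)=2$.
\end{example}

\subsection{Reduction to layered algebras}

Let $A=\k Q/\fa$ have global dimension at most two, and fix a minimal set of relations $R$. Since the global dimension is finite, $Q$ has no loops \cite{Ig}.

\begin{construction}\label{cons:layered}
Write $\rho\in R$ as $\rho=\sum_{i=1}^rc_ip_i$, with distinct paths $p_i$ and $c_i\neq0$. Take $r$ disjoint linearly oriented quivers of the same lengths as the $p_i$, and identify their terminal vertices. This gives a tree $T_\rho$ with root $o_\rho$ and initial vertices $l_1,\dots,l_r$. Put
\[
\widetilde Q=Q\sqcup\bigsqcup_{\rho\in R}T_\rho .
\]
Let $\tau\colon\widetilde Q\to Q$ be the identity on $Q$, and let it send the $i$-th branch of $T_\rho$ to $p_i$.

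We define a layered algebra $\Lambda_A$ with $J=\widetilde Q_0$. The set $I$ has three kinds of elements.
\begin{itemize}
\item An element $[\alpha]$ for each $\alpha\in\widetilde Q_1$, with $J_{[\alpha]}=\{\alpha^-,\alpha^+\}$.
\item An element $[m]$ for each non-initial vertex $m$ of a tree, with $J_{[m]}=\{m,\tau m\}$.
\item An element $[\rho]$ for each $\rho\in R$, with $J_{[\rho]}=\{l_1,\dots,l_r,\rho^-\}$.
\end{itemize}
For an initial vertex $m$ of $T_\rho$ we set $[m]=[\rho]$. The set $K$ has two kinds of elements.
\begin{itemize}
\item An element $s_\beta$ for each arrow $\beta$ of a tree. With $\alpha=\tau\beta$, we put
\[
J_{s_\beta}=\{\beta^-,\beta^+,\alpha^-,\alpha^+\},\qquad I_{s_\beta}=\{[\beta],[\alpha],[\beta^-],[\beta^+]\}.
\]
\item An element $s_\rho$ for each $\rho\in R$, with
\[
J_{s_\rho}=(T_\rho)_0,\qquad I_{s_\rho}=\{[\beta]\mid\beta\in(T_\rho)_1\}\cup\{[\rho]\}.
\]
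\end{itemize}
The relation from $[\rho]$ to $s_\rho$ has coefficient $c_i$ at $l_i$. Every other relation is the difference of two paths.
\end{construction}

For $s=s_\beta$, the sets $J_{a,s}$ with $a\in I_s$ are $\{\beta^-,\beta^+\}$, $\{\alpha^-,\alpha^+\}$, $\{\beta^-,\alpha^-\}$ and $\{\beta^+,\alpha^+\}$. Here we use $\alpha^-\neq\alpha^+$. For $s=s_\rho$, they are the edges of $T_\rho$ and the set $\{l_1,\dots,l_r\}$. In both cases they are pairwise distinct, so $\Lambda_A$ is indeed layered.

\begin{proposition}\label{prop:reduction}
There is a fully faithful exact functor $\Db(A)\to\Db(\Lambda_A)$.
\end{proposition}

\begin{proof}
Let $\Sigma$ consist of the arrows $x_{\alpha^-,[\alpha]}$, all arrows starting at a vertex $[m]$ or $[\rho]$, and the arrows $y_{s_\beta,\tau\beta^+}$ and $y_{s_\rho,o_\rho}$. Let $\mathcal M\subseteq\md\Lambda_A$ be the full subcategory of modules on which $\Sigma$ acts bijectively. It is closed under extensions.

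A module $V\in\mathcal M$ gives a representation $W$ of $\widetilde Q$, and isomorphisms $\theta_m\colon W_m\to W_{\tau m}$ for the vertices $m$ of the trees:
\[
W_m=V_m,\qquad W_\alpha=x_{\alpha^+,[\alpha]}\,x_{\alpha^-,[\alpha]}^{-1},\qquad\theta_m=x_{\tau m,[m]}\,x_{m,[m]}^{-1}.
\]
Giving the restriction of $V$ to $I\sqcup J$ is equivalent to giving an arbitrary such pair $(W,\theta)$. Omitting the first index of $y$, the relations ending at $s_\beta$ read
\[
y_{\beta^-}=y_{\beta^+}W_\beta,\qquad y_{\alpha^-}=y_{\alpha^+}W_\alpha,\qquad y_{\beta^-}=y_{\alpha^-}\theta_{\beta^-},\qquad y_{\beta^+}=y_{\alpha^+}\theta_{\beta^+}.
\]
The last three express all these arrows through the isomorphism $y_{\alpha^+}$. The first one then says
\begin{equation}\label{eq:square}
\theta_{\beta^+}W_\beta=W_\alpha\theta_{\beta^-}.
\end{equation}
The relations ending at $s_\rho$ read
\[
y_{\beta^-}=y_{\beta^+}W_\beta\quad(\beta\in(T_\rho)_1),\qquad\sum_ic_i\,y_{l_i}\theta_{l_i}^{-1}=0.
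\]
The former express all these arrows through the isomorphism $y_{o_\rho}$. By \eqref{eq:square}, the latter then says $\sum_ic_iW_{p_i}=0$.

Thus $V\mapsto W|_Q$ is an exact equivalence from $\mathcal M$ to the category of representations of $Q$ annihilated by $R$. Nilpotent representations are closed under extensions. So Lemma~\ref{lem:euler}(1) yields an exact fully faithful functor $F\colon\md A\to\md\Lambda_A$ whose image is closed under extensions.

We now compute $\chi_{\Lambda_A}$ on $\mathcal M$ by Lemma~\ref{lem:euler}(2), grouping the terms as follows.
\begin{itemize}
\item The vertices in $Q_0$ contribute $\sum_v\langle v,v\rangle$.
\item A vertex $[\alpha]$ and its two arrows contribute $-\langle\tau\alpha^-,\tau\alpha^+\rangle$.
\item A vertex $m$ of a tree cancels against $x_{m,[m]}$. A vertex $[m]$ or $[\rho]$ cancels against its arrow to $Q_0$.
\item The vertex $s_\beta$ cancels against $y_{\alpha^+}$. The arrows $y_{\beta^+},y_{\alpha^-},y_{\beta^-}$ cancel against the relations starting at $[\beta^+],[\alpha],[\beta]$, respectively. The remaining relation contributes $\langle\alpha^-,\alpha^+\rangle$, which cancels the contribution of $[\beta]$ in the second item.
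\item The vertex $s_\rho$ cancels against $y_{o_\rho}$, and each $y_{\beta^-}$ cancels against the relation starting at $[\beta]$. The remaining relation contributes $\langle\rho^-,\rho^+\rangle$.
\end{itemize}
The total is the formula for $\chi_A$. Hence Lemma~\ref{lem:ff} applies.
\end{proof}

\section{A configuration of rational curves over a point}\label{sec:curves}

Throughout this section, we fix a layered algebra $\Lambda$, a threefold $Y$ and a closed point $p\in Y$.

\subsection{Encoding the relations}

Let $t$ be the coordinate on $\mathbb A^1=\PP^1\setminus\{\infty\}$. For each $s\in K$, choose distinct points $t_{s,m}\in\mathbb A^1$, $m\in J_s$.

\begin{lemma}\label{lem:Delta}
For each $s\in K$, there are scalars $\mu_{s,m}\in\k^\times$, $m\in J_s$, and pairwise disjoint subsets $\Delta_{a,s}\subset\mathbb A^1\setminus\{t_{s,m}\mid m\in J_s\}$, $a\in I$, with the following properties. We have $|\Delta_{a,s}|=e(a,s)$, and if $a\in I_s$, then $\Delta_{a,s}$ consists of zeros of
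\[
f_{a,s}(t)=\sum_{m\in J_{a,s}}\frac{c^s_{a,m}\,\mu_{s,m}}{t-t_{s,m}}.
\]
\end{lemma}

\begin{proof}
Fix $a\in I_s$ and let $\mu=(\mu_{s,m})$ vary in $\k^{J_s}$. By partial fractions, the numerator of $f_{a,s}$ runs through all polynomials of degree less than $|J_{a,s}|$. So for general $\mu$ it has $e(a,s)$ distinct roots, none of which is a point $t_{s,m}$.

Now let $a\neq a'$ be in $I_s$, and let $t$ be different from all $t_{s,m}$. Then $f_{a,s}(t)$ and $f_{a',s}(t)$ are non-zero linear forms in $\mu$ with different supports, so their common kernel has codimension two. As $t$ moves in a curve, a general $\mu$ lies in none of these kernels. This defines disjoint sets $\Delta_{a,s}$ for $a\in I_s$. For $a\notin I_s$, choose $e(a,s)$ new points.
\end{proof}

\subsection{Curves in and through an exceptional plane}

\begin{lemma}\label{lem:curve}
Let $\ell\subset\PP^2$ be a line and $W\subset\PP^2$ a non-empty finite set. Let $t_1,\dots,t_r\in\PP^1$ be distinct, and let $w_1,\dots,w_r\in W\setminus\ell$, with repetitions allowed. Then there is a morphism $\varphi\colon\PP^1\to\PP^2$ of degree $d\geq1$ such that
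\begin{enumerate}
\item $\varphi(t_i)=w_i$, and $\varphi$ is an immersion at $t_i$ whose tangent direction avoids any finite set given in advance;
\item $\varphi(t)\notin W$ for $t\notin\{t_1,\dots,t_r\}$;
\item $\varphi^{-1}(\ell)$ consists of $d$ reduced points with distinct images.
\end{enumerate}
In particular, $\varphi$ is birational onto its image.
\end{lemma}

\begin{proof}
Take $d\geq2r+1$. Consider the vector space of triples of binary forms of degree $d$ whose value at $t_i$ lies on the line $w_i\subset\k^3$ for all $i$. Sections of $\cO(d)$ can be prescribed freely on any subscheme of length at most $2r+2$. Hence (1) is a non-empty open condition. Moreover, for distinct $t,t'\notin\{t_1,\dots,t_r\}$:
\begin{itemize}
\item having the value at $t$ on a given line of $\k^3$, possibly zero, is a condition of codimension two;
\item having a double zero at $t$ of the equation of $\ell$ is a condition of codimension two;
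\item having proportional values at $t$ and $t'$ which satisfy the equation of $\ell$ is a condition of codimension three.
\end{itemize}
The first two conditions vary in one-dimensional families, and the third in a two-dimensional family. So a general triple has no base points and satisfies (1)--(3). By (3), some fibre of $\varphi$ is a single reduced point, which gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:whisker}
There is a composition $Y_0\to Y$ of three blow-ups at points over $p$, whose last exceptional plane $E$ contains two distinct lines $\ell,\ell'$ and a finite set $\Xi\supseteq\ell\cap\ell'$ with the following property. For each $w\in(\ell\cup\ell')\setminus\Xi$, there is a smooth rational curve $n_w\subset Y_0$ over $p$ which meets $E$ only at $w$, and transversally.
\end{lemma}

\begin{proof}
Blow up $p$, with exceptional plane $F$. Choose affine coordinates $(u,v)$ on $F$ and blow up the point $(0,0)$, with exceptional plane $F'$. The strict transform of $F$ has a chart with coordinates $(u,v/u)$. Let $z$ be the origin of this chart. The two surfaces meet transversally at $z$. Blow up $z$, and let $\ell$ and $\ell'$ be the lines in $E$ given by their tangent planes.

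For $\ell$, take the strict transforms of the conics $v=cu^2$, $c\neq0$. In the chart above they are given by $v/u=cu$, so they realize all but two tangent directions at $z$. For $\ell'$, take the strict transforms of the lines in $F'$ through $z$.
\end{proof}

We call $n_w$ the \emph{whisker} at $w$. The plane $E$ has normal bundle $\cO(-1)$. Whiskers will be used to correct this negativity along curves in $E$.

\subsection{The threefold}

\begin{construction}\label{cons:X}
We construct $X\to Y_3\to Y_2\to Y_1\to Y_0$ in four steps.

\emph{Step 1: plane curves.} Choose distinct points $p_a\in\ell\setminus\Xi$ for $a\in I$, and distinct points $q_{s,m}\in E\setminus(\ell\cup\ell')$ for $s\in K$ and $m\in J_s$. Using Lemma~\ref{lem:curve} for the line $\ell'$, choose one after another morphisms $\varphi_\gamma\colon\PP^1\to E$ of degrees $d_\gamma$, for $\gamma\in J\sqcup K$, with the following prescribed values.
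\begin{itemize}
\item For $m\in J$: one point goes to $p_a$ for each $a$ with $m\notin J_a$, and one point goes to $q_{s,m}$ for each $s$ with $m\in J_s$.
\item For $s\in K$: the set $\Delta_{a,s}$ goes to $p_a$ for each $a$, and $t_{s,m}$ goes to $q_{s,m}$ for each $m\in J_s$.
\end{itemize}
Each time, $W$ consists of $\Xi$, all $p_a$, all $q_{s,m}$, and the points of $\ell'$ on the curves already chosen. We also require $\varphi_m$ and $\varphi_s$ to have different tangent directions at $q_{s,m}$. Then different curves meet $\ell'$ in disjoint sets, and exactly two branches pass through $q_{s,m}$.

\emph{Step 2: whiskers.} On $\ell'$, mark all $d_s$ points of each curve $\varphi_s$, and $d_m-1$ of the points of each curve $\varphi_m$. Take the whiskers at the marked points and at the points $p_a$. They can meet each other only outside $E$, so finitely many blow-ups at points outside $E$ make them disjoint. Then blow up all these whiskers, and call the result $Y_1$. The total transform of $E$ equals its strict transform, and is the blow-up of the plane at the feet of the whiskers.

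Let $E_a$ be the exceptional divisor over the whisker at $p_a$. Let $B$ be the sum of the exceptional divisors over the whiskers at the marked points. Put
\[
D=E+B,\qquad D_a=D+E_a .
\]

\emph{Step 3: separation.} Lift the curves $\varphi_\gamma$ to $Y_1$. Repeatedly blow up the singular points of their union other than the $q_{s,m}$. After finitely many steps we obtain $Y_2$ with smooth rational curves $C_\gamma$, identified with $\PP^1$ by the lifts of $\varphi_\gamma$. They are pairwise disjoint, except that for $m\in J_s$ the curves $C_m$ and $C_s$ meet at $q_{s,m}$, with different tangent directions.

\emph{Step 4: blowing up the curves.} Let $Y_3$ be the blow-up of $Y_2$ in all $C_m$, with exceptional divisors $G_m$. The strict transforms of the $C_s$, denoted by the same letters, are smooth and disjoint. The curve $C_s$ meets $G_m$ transversally at $t_{s,m}$ if $m\in J_s$, and misses it otherwise. Let $X$ be the blow-up of $Y_3$ in all $C_s$, with exceptional divisors $G_s$.
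\end{construction}

All centers lie over $p$. The ideal of a whisker restricts on $E$ to the ideal of its foot $w$. So its exceptional divisor pulls back on $C_\gamma$ to the scheme $\varphi_\gamma^{-1}(w)$, which is reduced by Lemma~\ref{lem:curve}. Together with $E\cdot C_\gamma=-d_\gamma$, this gives
\begin{equation}\label{eq:deg}
\begin{aligned}
&D\cdot C_m=-1,&&E_a\cap C_m=\emptyset\ \text{ if }m\in J_a,\qquad E_a\cdot C_m=1\ \text{ if }m\notin J_a,\\
&D\cdot C_s=0,&&E_a|_{C_s}=\Delta_{a,s}.
\end{aligned}
\end{equation}

\section{A realization on threefolds}\label{sec:real}

\subsection{The exceptional collection}

We use the following form of the blow-up formula.

\begin{theorem}[\cite{O1}]\label{thm:orlov}
Let $\sigma\colon\widetilde V\to V$ be the blow-up of a threefold at a point or a smooth curve. Then $\sigma^*$ is fully faithful. Suppose that the center is $C\cong\PP^1$, with exceptional divisor $j\colon G\to\widetilde V$ and projection $q\colon G\to C$. For a line bundle $\mathcal L$ on $C$, the sheaf $\Phi(\mathcal L)=j_*q^*\mathcal L$ is exceptional, and naturally in $F\in\Db(V)$ we have
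\[
\Hom^\bullet(\Phi(\mathcal L),\sigma^*F)=0,\qquad\Hom^\bullet(\sigma^*F,\Phi(\mathcal L))\cong\Hom^\bullet_C(F|_C,\mathcal L).
\]
\end{theorem}

Keep the notation of Construction~\ref{cons:X}. We define the following objects on $Y_1$, $Y_3$ and $X$, respectively, and regard them all as objects on $X$:
\[
Z_a=\cO_{D_a}(D_a),\qquad L_m=\cO_{G_m}(D)=\Phi\big(\cO(D)|_{C_m}\big),\qquad P_s=\Phi\big(\cO(D)|_{C_s}\otimes\cO(-\infty)\big).
\]
By \eqref{eq:deg}, both line bundles inside $\Phi$ have degree $-1$. So $L_m$ and $P_s$ are acyclic. The triangle $\cO\to\cO(D_a)\to Z_a$ shows that
\begin{equation}\label{eq:Z}
\Hom^\bullet(Z_a,F)\xrightarrow{\ \sim\ }\Hom^\bullet(\cO(D_a),F)\qquad\text{for acyclic }F.
\end{equation}

\begin{lemma}\label{lem:Z}
The objects $Z_a$, $a\in I$, are exceptional and mutually orthogonal.
\end{lemma}

\begin{proof}
We work on $Y_1$. The divisor $D_a$ is the sum of $E$ and pairwise disjoint ruled surfaces $N$ over whiskers, each meeting $E$ in one fibre.

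The inclusions $\cO\subset\cO(E)\subset\cO(D_a)$ filter $Z_a$ by $\cO_E(E)$ and the sheaves $\cO_N(E+N)$. The first is the pull-back of $\cO_{\PP^2}(-1)$. The others have degree $-1$ on the fibres of the rulings. Hence $Z_a$ is acyclic, and by \eqref{eq:Z},
\[
\mathbf R\!\Hom(Z_a,Z_b)\cong\operatorname{Cone}\big(\RG(\cO(-D_a))\to\RG(\cO(E_b-E_a))\big).
\]

The kernel of $\cO_{D_a}\to\cO_E$ is the sum of the sheaves $\cO_N(-E)$. These are pull-backs of $\cO_{\PP^1}(-1)$, so they are acyclic. Therefore $\RG(\cO_{D_a})=\k$. For $a=b$, the cone above is $\RG(\cO_{D_a})$, so $Z_a$ is exceptional.

For $a\neq b$, the map factors as
\[
\cO(-D_a)\to\cO(-E_a)\to\cO(E_b-E_a).
\]
The first arrow is an isomorphism on cohomology, because $\RG(\cO_{D_a})\to\RG(\cO_{E_a})$ is the identity of $\k$. The second has acyclic cokernel $\cO_{E_b}(E_b)$. So the cone is zero.
\end{proof}

\begin{proposition}\label{prop:End}
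The objects $Z_a$, $L_m$, $P_s[1]$, taken in this order, form a strong exceptional collection on $X$. The endomorphism algebra of their direct sum $T$ is isomorphic to $\Lambda$.
\end{proposition}

\begin{proof}
The $L_m$ have disjoint supports, and so do the $P_s$. By Lemma~\ref{lem:Z} and Theorem~\ref{thm:orlov}, we have an exceptional collection with three blocks of mutually orthogonal objects. We compute the morphisms between the blocks, using Theorem~\ref{thm:orlov}, \eqref{eq:deg} and \eqref{eq:Z}.

First,
\[
\Hom^\bullet(Z_a,L_m)\cong H^\bullet(C_m,\cO(-E_a)).
\]
This is $\k$ in degree zero if $m\in J_a$, and vanishes otherwise. For $m\in J_a$, the divisors $E_a$ and $G_m$ are disjoint. We let $x_{m,a}$ be the generator which corresponds under \eqref{eq:Z} to the restriction map
\[
\cO(D_a)\to\cO_{G_m}(D_a)=L_m .
\]

Second, $L_m(-D)|_{C_s}$ is the skyscraper sheaf $\cO_{t_{s,m}}$ if $m\in J_s$, and zero otherwise. In the first case
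\[
\Hom^\bullet(L_m,P_s)\cong\Ext^\bullet_{\PP^1}(\cO_{t_{s,m}},\cO(-\infty))
\]
is $\k$ in degree one. We let $y_{s,m}\colon L_m\to P_s[1]$ be the class of the extension
\[
0\to\cO(-\infty)\to\cO(t_{s,m}-\infty)\to\cO_{t_{s,m}}\to0,
\]
whose last map sends $\mu_{s,m}/(t-t_{s,m})$ to $1$.

Third,
\[
\Hom^\bullet(Z_a,P_s)\cong H^\bullet(\PP^1,\cO(-\infty-\Delta_{a,s}))
\]
is concentrated in degree one, of dimension $e(a,s)$. Thus the collection is strong.

It remains to find the compositions. The isomorphisms used above are natural, so we may restrict to $C_s$ and twist by $\cO(-D)$. Then $x_{m,a}$ becomes the evaluation of rational functions $\cO(\Delta_{a,s})\to\cO_{t_{s,m}}$. Consider the sequence
\[
0\to\cO(-\infty-\Delta_{a,s})\to\mathcal L\to\bigoplus_{m\in J_{a,s}}\mathcal L|_{t_{s,m}}\to0,
\qquad
\mathcal L=\cO\Big(\sum_{m\in J_{a,s}}t_{s,m}-\infty-\Delta_{a,s}\Big).
\]
Up to one overall sign, $y_{s,m}x_{m,a}$ is the image of the principal part $\mu_{s,m}/(t-t_{s,m})$ under its connecting homomorphism. There are two cases.
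\begin{enumerate}
\item If $a\notin I_s$, then $\deg\mathcal L=-1$ and the connecting homomorphism is bijective. So the compositions $y_{s,m}x_{m,a}$ form a basis of $\Hom(Z_a,P_s[1])$.
\item If $a\in I_s$, then $\deg\mathcal L=0$. The connecting homomorphism is surjective, and its kernel is the image of the line $H^0(\mathcal L)$. By Lemma~\ref{lem:Delta}, this line is spanned by $f_{a,s}$. So the compositions span $\Hom(Z_a,P_s[1])$, and the only relation between them is \eqref{eq:rel}.
\end{enumerate}
This proves $\End(T)\cong\Lambda$.
\end{proof}

\begin{example}
For the algebra in Example~\ref{exm:can}, the plane curve $\varphi_s$ has two branches through $p_a$, whose parameters are the two finite zeros of $f_{a,s}$. The three principal parts span the two-dimensional space $H^1(\PP^1,\cO(-3))$, and $f_{a,s}$ gives the relation between them.
\end{example}

\subsection{The embedding theorem}

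\begin{theorem}\label{thm:main}
Let $A$ be a finite-dimensional algebra with $\gl A\leq2$, let $Y$ be a threefold and let $p\in Y$ be a closed point. There is a composition $\pi\colon X\to Y$ of blow-ups at points and smooth rational curves over $p$, and a fully faithful exact functor $\Db(A)\to\Db(X)$. Its image is admissible and consists of objects supported on $\pi^{-1}(p)$.
\end{theorem}

\begin{proof}
We may assume that $A$ is basic. Apply Construction~\ref{cons:X} to $\Lambda=\Lambda_A$, and let $T$ be as in Proposition~\ref{prop:End}. The derived dual $T^\vee$ is supported on $\pi^{-1}(p)$, has no self-extensions in non-zero degrees, and has endomorphism algebra $\Lambda^{\mathrm{op}}$. By tilting theory \cite{Bd,Ke}, the thick subcategory it generates is equivalent to the perfect derived category of right $\Lambda^{\mathrm{op}}$-modules, which is $\Db(\Lambda)$. Composing with Proposition~\ref{prop:reduction} gives the functor.

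Since $A$ has finite global dimension, $\Db(A)$ is saturated, that is, all its cohomological functors of finite type are representable. A saturated full triangulated subcategory of $\Db(X)$ is admissible. For both facts, see \cite{BK}.
\end{proof}

The lower bound in the next corollary is due to Belmans--Raedschelders \cite{BR}. We recall the short argument.

\begin{corollary}\label{cor:sharp}
Suppose that $\gl A\leq2$ and that the form $\chi_A(u,v)-\chi_A(v,u)$ has rank greater than two. Then the least dimension of a variety $X$ with a fully faithful exact functor $\Db(A)\to\Db(X)$ is exactly three. This holds, for example, for the path algebra of a quiver of type $A_4$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} gives a threefold. On a surface $S$, the Riemann--Roch formula gives
\[
\chi(F,G)-\chi(G,F)=K_S\cdot\big(\operatorname{rk}(G)\,c_1(F)-\operatorname{rk}(F)\,c_1(G)\big).
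\]
This form has rank at most two. On a curve, the corresponding form depends only on rank and degree, and on a point it is zero. For type $A_4$, the matrix of the form in the basis of simple modules has Pfaffian $\pm1$, so its rank is four.
\end{proof}

\subsection{Phantoms in birational classes}

We need an algebra of global dimension two with a phantom. Phantoms for three vertices were first constructed by Liu--Shen \cite{LS}, and we claim no priority for this phenomenon. In order to cover every characteristic, we include an example that can be checked by hand. Its modules are analogues of the Brill--Noether exceptional objects of Alexeev--Kuznetsov \cite{AK}.

\begin{lemma}\label{lem:phantom}
There is an algebra $A$ with $\gl A\leq2$ such that $\Db(A)$ contains a phantom.
\end{lemma}

\begin{proof}
Let $H$ be the path algebra of the quiver with four arrows $\mathsf a,\mathsf b,\mathsf c,\mathsf d\colon1\to2$. Let $U$ be the following representation. The space $U_1$ has basis $r_1,\dots,r_7$, the space $U_2$ has basis $u_0,u_1,v_0,v_1,v_2$, and with $z=u_0-v_0$ the arrows act by
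\[
\begin{array}{c|ccccccc}
&r_1&r_2&r_3&r_4&r_5&r_6&r_7\\\hline
\mathsf a&u_0&0&0&0&u_1&u_1&0\\
\mathsf b&0&v_0&0&z+v_1&u_1+v_2&0&0\\
\mathsf c&0&0&v_0&0&0&z+v_1&u_1+v_2\\
\mathsf d&u_1&v_1&v_2&u_1&v_1&v_2&z
\end{array}
\]
Consider the subrepresentations
\[
K_1=\langle r_4,\dots,r_7;\,u_1,v_1,v_2,z\rangle,\quad K_2=\langle r_2,r_3;\,v_0,v_1,v_2\rangle,\quad K_3=\langle r_1;\,u_0,u_1\rangle .
\]
None of them contains another. The quotients $N_i=U/K_i$ have dimension vectors $(3,1)$, $(5,2)$ and $(6,3)$. It follows that $\chi_H(K_i,N_j)$ is $0$ for $i=j$, and $1$ for $i>j$. We claim that $\dim\Hom_H(K_i,N_j)$ takes the same values, so that $\Ext^1_H(K_i,N_j)=0$ for $i\geq j$.
\begin{itemize}
\item On $N_1$, the arrow $\mathsf d$ is zero and $(\mathsf a,\mathsf b,\mathsf c)$ is bijective. So $\Hom(K_i,N_1)$ is dual to the cokernel of $\mathsf d$ on $K_i$. Its dimension is $0,1,1$ for $i=1,2,3$.
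\item For any $N$, the space $\Hom(K_3,N)$ is $\ker\mathsf b\cap\ker\mathsf c$ on $N$. It is spanned by $r_1$ for $N=N_2$, and is zero for $N=N_3$.
\item A morphism $K_2\to N_2$ is a pair $(\xi,\eta)$ with $\mathsf a\xi=\mathsf c\xi=0$, $\mathsf a\eta=\mathsf b\eta=0$ and $\mathsf b\xi=\mathsf c\eta$. The first four equations give $\xi\in\k r_4$ and $\eta\in\k r_7$. In $N_2$ we have $\mathsf br_4=u_0$ and $\mathsf cr_7=u_1$, so $\xi=\eta=0$.
\end{itemize}

Let $A$ be the one-point extension of $H$ by $U$. It has a third vertex $0$, whose projective module $P$ has radical $U$, and $\gl A\leq2$. Put $M_i=P/K_i$. Projective $H$-modules remain projective over $A$. So applying $\Hom^\bullet(-,M_j)$ to $0\to K_i\to P\to M_i\to0$ gives an exact sequence
\[
0\to\Hom_A(M_i,M_j)\to\k\to\Hom_H(K_i,N_j)\to\Ext^1_A(M_i,M_j)\to0
\]
and an isomorphism $\Ext^2_A(M_i,M_j)\cong\Ext^1_H(K_i,N_j)$. The middle map sends $1$ to the composition $K_i\to U\to N_j$, which is non-zero for $i\neq j$. Hence $(M_1,M_2,M_3)$ is an exceptional collection, and $\Hom_A(M_i,M_j)=0$ for all $i\neq j$.

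The modules filtered by such a family of orthogonal bricks form a subcategory closed under kernels, cokernels and extensions \cite[\S1.2]{Ri}. All cohomology modules of objects in $\langle M_1,M_2,M_3\rangle$ therefore have such filtrations. A simple $A$-module has none, so $\mathcal N=\langle M_1,M_2,M_3\rangle^\perp$ is non-zero.

Finally, the three indecomposable projectives form a full exceptional collection. The Grothendieck group and Hochschild homology are additive under semiorthogonal decompositions, so both vanish for $\mathcal N$.
\end{proof}

\begin{theorem}\label{thm:phantom}
Let $Y$ be a threefold and $p\in Y$ a closed point. There is a composition $\pi\colon X\to Y$ of blow-ups at points and smooth rational curves over $p$, such that $\Db(X)$ contains a phantom whose objects are supported on $\pi^{-1}(p)$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} to the algebra of Lemma~\ref{lem:phantom}. The image of $\mathcal N$ is admissible in an admissible subcategory of $\Db(X)$, hence admissible in $\Db(X)$. The embedding is the composition of the derived functor of an exact functor with a tilting equivalence. It therefore lifts to dg enhancements, and the Hochschild homology of $\mathcal N$ is unchanged.
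\end{proof}

\end{document}
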